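# Symmetric exceptional collections on toric varieties and the Merkurjev–Panin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth projective toric variety has a full exceptional collection, defined over $\mathbb Z$, that is permuted by all its automorphisms. Consequently every smooth projective toric variety over any field, split or not, has a full exceptional collection, and its geometric Grothendieck group is a permutation Galois module. This answers questions of Merkurjev–Panin (1997) and Ballard–Duncan–McFaddin. We also treat twisted forms over a base scheme, and determine when the objects descend or can be linearized.

## 1. Introduction

Let $\Sigma$ be a smooth projective fan in a lattice $N$ of rank $n$. Let $G=\operatorname{Aut}(\Sigma)\subset GL(N)$, and let $X$ be the associated toric scheme over $\mathbb Z$.

Hüttemann [Hü] showed that, over any commutative ring, the derived category of $X$ is generated by one line bundle for each cone. These generators are permuted by $G$, but they are redundant. Kawamata [Ka] constructed a full exceptional collection on $X_{\mathbb C}$. It has no redundancy, but it comes from a run of the minimal model program, which breaks the symmetry.

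For non-split tori one needs both properties at once. There are three versions of the problem.

* Merkurjev and Panin [MP, after Cor. 7.8] asked whether $K_0(\mathcal X_{k^s})$ is a permutation Galois module for every smooth projective toric variety $\mathcal X$ over a field $k$.
* Ballard, Duncan and McFaddin [BDM, Question 1.1] asked whether every such $\mathcal X$ has a full exceptional collection.
* Castravet and Tevelev [CT1, CT2] raised the question of exceptional collections invariant under a finite group. The existence of a $G$-stable full exceptional collection is known as the *geometric Merkurjev–Panin conjecture* [EHLZ].

### Previous results

Merkurjev and Panin proved that $K_0(\mathcal X_{k^s})$ is a direct summand of a permutation module. Symmetric collections are known for surfaces, Losev–Manin spaces and several families of Fano varieties [Xie, BDM, CT1].

For general $\Sigma$, Erman, Hanlon, Liu and Zheng [EHLZ] found a symmetric collection in a larger category, the Cox category. Gui, Qin, Shen and Xiong [GQSX] proved that the *rational* cohomology of $X_{\mathbb C}$ is a permutation representation of $G$.

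The strongest result so far is due to Wuebben [Wu], who settled the *Fano* case. He obtains a $G$-stable linearized collection over $\mathbb C$, exceptional collections on forms in characteristic zero, and the permutation property over every field.

### New results

We remove the Fano hypothesis and the restriction on the characteristic.

**Theorem A.** *For every smooth projective fan there are perfect complexes $E_1,\dots,E_m$ on $X$ such that:*

1. *$R\operatorname{Hom}(E_i,E_i)=\mathbb Z$, and $R\operatorname{Hom}(E_j,E_i)=0$ for $j>i$;*
2. *the $E_i$ generate $\operatorname{Perf}(X)$;*
3. *$G$ permutes their isomorphism classes.*

*Over any field $k$, the whole group $\operatorname{Aut}(X_k)$ permutes the isomorphism classes of their base changes.*

Here $m$ is necessarily the number of maximal cones of $\Sigma$.

**Theorem B.** *Let $S$ be a quasi-compact quasi-separated scheme, and let $\mathcal X\to S$ be étale-locally isomorphic to $X_S\to S$. There are finite étale $S$-schemes $S_j$, of total degree $m$, classes $\tau_j\in H^2_{\text{ét}}(S_j,\mathbb G_m)$, and an $S$-linear semiorthogonal decomposition*
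$$\operatorname{Perf}(\mathcal X)=\langle \operatorname{Perf}(S_1,\tau_1),\dots,\operatorname{Perf}(S_l,\tau_l)\rangle .$$

Over a field, an exceptional object is allowed to have a division algebra of endomorphisms, as in [BDM].

**Corollary C.** *Let $\mathcal X$ be a smooth projective toric variety over any field $k$. The torus need not be split, and $\mathcal X$ need not have a rational point. Then:*

1. *$D^b(\mathcal X)$ has a full exceptional collection;*
2. *$K_0(\mathcal X_{k^s})$ is a permutation $\operatorname{Gal}(k^s/k)$-module;*
3. *$K_*(\mathcal X)\cong K_*(\mathcal A)$ for a separable $k$-algebra $\mathcal A$.*

For the last theorem, let $\Gamma$ be one of the following:

* a finite subgroup of $\operatorname{Aut}(X_k)$, with $k$ algebraically closed;
* the group $\operatorname{Gal}(k^s/k)$, acting on $X_{k^s}\cong\mathcal X_{k^s}$ for a $k$-form $\mathcal X$.

Call an object *linearizable* if it has an equivariant structure for the stabilizer in $\Gamma$ of its isomorphism class. In the Galois case this means that it descends to the fixed field of that stabilizer.

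**Theorem D.** *The following are equivalent:*

1. *every line bundle is linearizable;*
2. *every $E_i$ is linearizable;*
3. *some $\Gamma$-stable full exceptional collection consists of linearizable objects.*

*They hold if $\Gamma$ fixes a point. In particular, if $\mathcal X(k)\neq\varnothing$, the algebra $\mathcal A$ of Corollary C can be taken to be étale.*

This answers the linearized form of the Castravet–Tevelev question. Some condition is needed, since linearization can fail already on $\mathbb P^1$ [Wu]. We do not claim that the $E_i$ are sheaves, or that the collection is strong.

### Method

The $E_i$ are mirror to the Lefschetz thimbles of a $G$-invariant Morse function. Invariant Morse approximation goes back to Roberts [Ro], and it is used for this problem in [GQSX, Wu].

Outside the Fano case the usual mirror Laurent polynomial can have too many critical points, and then its Fukaya–Seidel category is too large. One expects to keep only the critical points lying over the moment polytope [AKO, Ab, FOOO]. The new step is to show, equivariantly, that this part of the mirror is a Lefschetz fibration with exactly the right category.

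With the Kähler potential $\sum|z_\rho|$, the superpotential satisfies, up to a small error, the identities that relate $\sum\zeta_i^2$ to $\sum|\zeta_i|^2$ on $\mathbb C^n$ (Lemma 3.1). One contact vector field then compares the stop $\{\operatorname{Re}W\ge0\}$ with both the Legendrian of the fan and a fibre of $W$. In contrast with [GS, Zh], the skeleton of the fibre is never computed.

For $n\le1$, Theorem A is given by $\mathcal O$ on a point and by $\mathcal O,\mathcal O(1)$ on $\mathbb P^1$. In §§2–6 we assume $n\ge2$.

## 2. Results used from symplectic topology

Let $M$ be the dual lattice of $N$, let $v_\rho$ be the primitive ray generators, and put $\mathbb T=M_{\mathbb R}/2\pi M$. Write $(\theta,p)\in\mathbb T\times N_{\mathbb R}=T^*\mathbb T$ and $\theta_\rho=\theta(v_\rho)$. The group $G$ acts on $T^*\mathbb T$ and on the cosphere bundle $S^*\mathbb T$.

### Stops

For a closed set $K\subset S^*\mathbb T$, let $\mathcal W(K)$ be the partially wrapped Fukaya category of $T^*\mathbb T$ with stop $K$ [GPS1, GPS2]. We use coefficients $\mathbb Z$ and the standard grading and orientation data of a cotangent bundle, which $G$ preserves.

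The objects are exact cylindrical Lagrangians that avoid $K$ at infinity. The cohomology of $\operatorname{Hom}(L,L')$ is $\varinjlim HF^*(L^w,L')$, taken over positive isotopies $L\leadsto L^w$ that avoid $K$. Isotopies that avoid $K$ induce isomorphisms of objects.

An inclusion $K\supset K'$ gives a canonical functor $\mathcal W(K)\to\mathcal W(K')$, $L\mapsto L$. Call the inclusion *trivial* if this functor is a quasi-equivalence.

**Lemma 2.1.**

(a) *If the inclusions $K_1\supset K_2\supset\cdots$ are trivial, so is $K_1\supset\bigcap K_j$.*

(b) *Let $\xi$ be a contact vector field whose flow satisfies $\xi^tK\subset K$ for $t\geq 0$. Let $K_\infty=\bigcap_{t\ge0}\xi^tK$ be the attractor. Then $K\supset K_\infty$ is trivial.*

*Proof.* (a) By compactness, each Lagrangian and each isotopy that avoids $\bigcap K_j$ avoids some $K_j$. Thus $H^*\mathcal W(\bigcap K_j)=\varinjlim H^*\mathcal W(K_j)$.

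(b) By (a), it suffices to treat $K\supset\xi^tK$. This is invariance under contact isotopy ([GPS1, Lemma 3.33], [GPS2, Thm. 1.4]), and we recall the reason. Extend $\xi^{-s}$ to a Hamiltonian flow $\psi_s$ that is homogeneous at infinity. Consider the composite
$$\mathcal W(K)\longrightarrow\mathcal W(\xi^tK)\xrightarrow[\sim]{\ \psi_t\ }\mathcal W(K).$$
For $s\ge0$, the map $\psi_s$ carries Lagrangians and wrappings that avoid $K$ to ones that avoid $K$. On cohomology the composite is therefore transport along the isotopies $\psi_sL$, which is isomorphic to the identity. ∎

For $G$-invariant closed sets, write $K\sim K'$ if they are joined by a zigzag of trivial inclusions of $G$-invariant closed sets. The functors $L\mapsto L$ commute with $G$. So a $G$-stable full exceptional collection in $\mathcal W(K)$ gives one in $\mathcal W(K')$.

**Lemma 2.2.** *Let $A_t$ and $\xi_t$, for $t\in[0,1]$, be smooth families of $G$-invariant functions and $G$-invariant contact vector fields on $S^*\mathbb T$. Suppose that $\xi_tA_t>0$ on $\{A_t=0\}$. Then $\{A_0\ge0\}\sim\{A_1\ge0\}$.*

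*Proof.* Put $K_t=\{A_t\ge0\}$. Fix $t_0$ and let $\xi=\xi_{t_0}$. For $t$ near $t_0$, the field $\xi$ points strictly into $K_t$, and $\xi^1K_{t_0}\subset K_t\subset\xi^{-1}K_{t_0}$. Hence $K_t$ and $K_{t_0}$ have the same attractor under $\xi$, and it is $G$-invariant. Lemma 2.1(b) gives $K_t\sim K_{t_0}$. ∎

### The Legendrian of the fan

Let $p_\rho\colon N_{\mathbb R}\to\mathbb R_{\ge0}$ be the function that is linear on each cone and has $p_\rho(v_{\rho'})=\delta_{\rho\rho'}$. On $S^*\mathbb T$ define
$$w=\frac{\sum_\rho p_\rho e^{i\theta_\rho}}{\sum_\rho p_\rho},\qquad \Lambda=\{\operatorname{Re}w=1\}.$$
Thus $(\theta,p)\in\Lambda$ if and only if $\theta_\rho\in2\pi\mathbb Z$ whenever $p_\rho>0$. As $\Sigma$ is smooth, $\Lambda$ is the boundary at infinity of $\bigcup_\sigma\sigma^\perp\times\sigma$.

**Theorem 2.3** ([GPS3], [BH]). *There is an equivalence $\operatorname{Perf}\mathcal W(\Lambda)\simeq\operatorname{Perf}(X)$ that is compatible with the action of $G$ on isomorphism classes of objects.*

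This combines two results.

* By [GPS3, Thm. 1.1], for a closed subanalytic isotropic $\Lambda$ there is a canonical equivalence between $\operatorname{Perf}\mathcal W(\Lambda)^{\mathrm{op}}$ and the compact objects of $\operatorname{Sh}_\Lambda(\mathbb T;\mathbb Z)$, the category of sheaves with microsupport at infinity in $\Lambda$.
* The coherent–constructible correspondence identifies $\operatorname{Sh}_\Lambda(\mathbb T;\mathbb Z)$ with $D_{\mathrm{qc}}(X)$. It originates with Bondal and [FLTZ], and is proved over $\mathbb C$ in [Ku]. For smooth projective fans and arbitrary coefficients it is [BH, Thm. C and the remark after Thm. A].

The first equivalence is natural for analytic automorphisms of $\mathbb T$, and the second is constructed functorially from the fan. So both commute with $G$. Duality on $\operatorname{Perf}(X)$ removes the "op". The automorphism $-1$ of $\mathbb T$ passes between the conventions $\sigma$ and $-\sigma$. These two operations also commute with $G$.

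### Thimbles

Let $\varphi$ be strictly plurisubharmonic and $W$ holomorphic on a complex manifold, and suppose that $E=\{\varphi\le1,\ |W|\le r\}$ is compact. Suppose that the critical points of $W$ in $E$ are nondegenerate and interior, and that $W|_{\{\varphi=1\}}$ is a submersion along $E$. Then $W|_E$ is a *Stein Lefschetz fibration* [GP].

Choose disjoint paths from the critical values to points of the circle $|W|=r$ other than $r$. Suppose that the thimbles over these paths avoid $\{\varphi=1\}$. Suppose also that, for a function $f$ and a large constant $\kappa$, the form
$$\lambda'=-d\bigl(\varphi+\tfrac\kappa4|W|^2\bigr)\circ J-df$$
vanishes on the thimbles and has outward Liouville field along both faces of $E$. Round the corners and let $\widehat E$ be the completion. Let $F\subset\partial_\infty\widehat E$ be the fibre over $r$, with a collar removed.

**Theorem 2.4** ([Se], [GP], [GPS2]). *The completed thimbles, ordered by the endpoints of their paths, form a full exceptional collection in $\mathcal W(\widehat E,F)$.*

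Exceptionality is classical [Se], and generation is [GPS2, Cor. 1.17]. There a Lefschetz fibration is presented as $F\times D^2$ with handles attached along the vanishing cycles, the thimbles being the cocores. The passage to that presentation is [GP, Prop. 6.2].

We allow several critical points over one critical value. They then share a path and have disjoint thimbles. A small perturbation of $W$ separates the values and only deforms the data above, so this case follows from the usual one.

## 3. The potential over the moment polytope

Choose a $G$-invariant ample divisor $\sum a_\rho D_\rho$ with all $a_\rho>0$. The polytope $P=\{u\in M_{\mathbb R}:u(v_\rho)\le a_\rho\}$ has normal fan $\Sigma$. If a set of rays spans no cone, the corresponding facets have no common point. By compactness there is $\gamma>0$ such that
$$\text{for every }u\in P,\text{ the rays with }a_\rho-u(v_\rho)<\gamma\text{ lie in one cone of }\Sigma. \tag{3.1}$$

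Let $Y=M_{\mathbb C}/2\pi iM$, with points $u+i\theta$ and complex structure $J$. For a large real parameter $R$ put
$$z_\rho=e^{u(v_\rho)+i\theta_\rho-Ra_\rho},\qquad r_\rho=|z_\rho|,\qquad \varphi=\sum r_\rho,\qquad W_0=\sum z_\rho,\qquad V=\{\varphi\le1\}.$$
The functions $\varphi$ and $W_0$ are $G$-invariant.

The function $\varphi$ is strictly convex and superlinear in $u$. Hence $u\mapsto p=\partial\varphi/\partial u=\sum r_\rho v_\rho$ is a diffeomorphism $M_{\mathbb R}\to N_{\mathbb R}$. It identifies $Y$ equivariantly with $T^*\mathbb T$, and
$$\lambda:=-d\varphi\circ J=p\cdot d\theta .$$
The Kähler metric $h=d\lambda(\cdot,J\cdot)$ gives a tangent vector $x\in M_{\mathbb C}$ the squared length $\sum r_\rho|x(v_\rho)|^2$. The Liouville field is $Z=\nabla\varphi=p\,\partial_p$. For large $R$ we have $\min\varphi<1$. So $V$ is a Liouville domain with completion $T^*\mathbb T$, and $\partial V=S^*\mathbb T$.

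Put $\eta=e^{-\gamma R}$. **The constants in $O(\eta)$ depend only on $\Sigma$.**

**Lemma 3.1.** *Let $W=W_0$ and $q=|\nabla\operatorname{Re}W|^2$. On $V$ we have*
$$|Z|^2=\varphi+O(\eta),\quad q=\varphi+O(\eta),\quad ZW=W+O(\eta),\quad |W|\le\varphi+O(\eta). \tag{3.2}$$
*On $\partial V=S^*\mathbb T$ we have*
$$W=w+O(\eta). \tag{3.3}$$

*Proof.* Fix a point of $V$. All $r_\rho\le1$, so $u/R\in P$. By (3.1) there is a maximal cone $\sigma$ with $r_\rho\le\eta$ for all $\rho\notin\sigma$.

Give $\mathbb C^{\Sigma(1)}$ the Hermitian product $(b,b')=\sum r_\rho b_\rho\overline{b'_\rho}$. The map $x\mapsto(x(v_\rho))_\rho$ embeds the tangent space isometrically. Let $\Pi$ be the orthogonal projection onto its image. Put $\mathbf 1=(1)_\rho$ and $\zeta=(e^{-i\theta_\rho})_\rho$. Then $d\varphi=\operatorname{Re}(\cdot,\mathbf 1)$ and $dW=(\cdot,\zeta)$, so
$$|Z|^2=(\Pi\mathbf 1,\Pi\mathbf 1),\qquad q=(\Pi\zeta,\Pi\zeta),\qquad ZW=(\Pi\mathbf 1,\Pi\zeta).$$
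Without $\Pi$, these three products are $\varphi$, $\varphi$ and $W$.

Suppose all $|b_\rho|\le1$. The $v_\rho$ with $\rho\in\sigma$ form a basis, so there is a bounded $x$ with $x(v_\rho)=b_\rho$ for $\rho\in\sigma$. Hence $|b-\Pi b|^2=O(\eta)$. The first three estimates now follow from
$$(b,b')-(\Pi b,\Pi b')=(b-\Pi b,\ b'-\Pi b').$$
The fourth is the triangle inequality.

Finally, $p=\sum_{\rho\in\sigma}r_\rho v_\rho+O(\eta)$, and the functions $p_\rho$ are Lipschitz. So $p_\rho=r_\rho+O(\eta)$ for every $\rho$. On $\partial V$ we have $\sum r_\rho=1$, which gives (3.3). ∎

The next lemma is [Wu, Lemma 2.1]; see also [Ro, GQSX]. We include the short proof.

**Lemma 3.2.** *There is a finite-dimensional space $\mathcal P$ of $G$-invariant Laurent polynomials such that, for generic $P'\in\mathcal P$, all critical points of $W_0+P'$ are nondegenerate.*

*Proof.* Take a finite-dimensional $G$-stable space of Laurent polynomials that interpolates arbitrary 2-jets at any $|G|$ points. Let $\mathcal P$ be its invariant part. By averaging, if $y\in Y$ has stabilizer $H$, then $\mathcal P$ surjects onto the $H$-invariant 2-jets at $y$.

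The points with stabilizer $H$ form a variety of dimension at most $d=\operatorname{rk}M^H$. In logarithmic coordinates centred at $y$, the group $H$ acts linearly on $M_{\mathbb C}$. The vanishing of an invariant differential imposes $d$ conditions. The representation is real, so it has a nondegenerate invariant quadratic form. Degeneracy of the Hessian therefore imposes one more condition. The pairs $(y,P')$ with $y$ a degenerate critical point thus form a set of dimension less than $\dim\mathcal P$. ∎

For each large $R$, choose such a $P'$ with $|P'|\le\eta$ and $|dP'|_h\le\eta$ on $V$. Then (3.2) and (3.3) hold for $W_0+P'$. At a critical point in $V$ we have $q=0$, so both $\varphi$ and the critical value are $O(\eta)$.

Now subtract a suitable generic constant of size $O(\eta)$. We obtain a $G$-invariant holomorphic function
$$W=A+iB$$
with the following properties:

* it satisfies (3.2) and (3.3);
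* its critical points in $V$ are nondegenerate and have $\varphi=O(\eta)$;
* their critical values have negative real part, and distinct critical values have distinct arguments.

## 4. A contact vector field

For $\kappa\ge0$ put
$$\lambda_\kappa=-d\bigl(\varphi+\tfrac\kappa4|W|^2\bigr)\circ J=\lambda+\tfrac\kappa2(A\,dB-B\,dA).$$
The associated metric is $h_\kappa=h+\kappa(dA^2+dB^2)$. Let $Z_\kappa$ be the Liouville field. Gradients and norms without an index refer to $h$.

In this section we work on $\{1/4\le\varphi\le1\}$, where $q$ is bounded below for large $R$. All estimates are uniform in $\kappa$. Put $\nu=1+\kappa q$.

The vectors $\nabla A$ and $\nabla B=J\nabla A$ span the orthogonal complement of $\ker dW$ for every $h_\kappa$. Also $\nabla^\kappa A=\nabla A/\nu$ and $\nabla^\kappa B=\nabla B/\nu$. Let $Z^\perp$ be the component of $Z$ in $\ker dW$. Since $Z_\kappa$ is the $h_\kappa$-gradient of $\varphi+\frac\kappa4|W|^2$,
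$$Z_\kappa=Z^\perp+\frac{(Z_\kappa A)\nabla A+(Z_\kappa B)\nabla B}{q},\qquad Z_\kappa W=\frac{ZW+\kappa qW/2}{\nu}=\mu W+O(\eta), \tag{4.1}$$
where $\mu=(1+\kappa q/2)/\nu\in[\frac12,1]$. From (3.2) we get
$$q|Z^\perp|^2=q|Z|^2-|ZW|^2=\varphi^2-|W|^2+O(\eta), \tag{4.2}$$
and then
$$Z_\kappa\varphi=\varphi-(1-\mu)\frac{|W|^2}{\varphi}+O(\eta)\ge\frac\varphi2+O(\eta),\qquad Z_\kappa|W|^2\ge|W|^2+O(\eta). \tag{4.3}$$

Put $\delta=1/100$. Choose a smooth convex function $\chi$ with $\chi(t)=|t|$ for $|t|\ge\delta$, and let $\ell(x,y)=\frac12(x+y+\chi(x-y))$ be the corresponding smoothed maximum. For $b\in[\frac12,2]$ define
$$V_b=\{\ell(\varphi-1,\ |W|-b)\le0\}\subset V.$$
This is $\{\varphi\le1,\ |W|\le b\}$ with its corners rounded, and $V_2=V$.

Where $\varphi<1-2\delta$, the boundary $\partial V_b$ is $\{|W|=b\}$. Where $|W|<b-2\delta$, it is $\{\varphi=1\}$. In particular $\varphi>1/4$ on $\partial V_b$. By (4.3), for large $R$ the pairs $(V_b,\lambda_\kappa)$ form a smooth family of Liouville domains with $G$-action.

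Let $s$ be the function near $\partial V_b$ with $s|_{\partial V_b}=1$ and $Z_\kappa s=s$. Along $\partial V_b$,
$$ds=\alpha\,d\varphi+\beta\,(A\,dA+B\,dB).$$
Here $\alpha,\beta\ge0$ are not both zero. Moreover $\alpha>0$ implies $\varphi\ge1-2\delta$, and $\beta>0$ implies $|W|\ge b-2\delta$. Where $\alpha=0$ we have $|W|=b$.

**Lemma 4.1.** *Let $\xi$ be the contact vector field on $\partial V_b$ with $\lambda_\kappa(\xi)=-B$. It is $G$-invariant, and*
$$\nu\,\xi A=\alpha\bigl(\varphi^2-A^2+O(\eta)\bigr)+\beta qB^2. \tag{4.4}$$
*At points where $\alpha=0$ and $B=0$,*
$$\xi=-(\beta qA/\nu)\,Z^\perp. \tag{4.5}$$

*Proof.* Define Hamiltonian fields by $\iota_{X_f}d\lambda_\kappa=df$, so that $X_f=-J\nabla^\kappa f$. Let $\widetilde B$ be the extension of $B|_{\partial V_b}$ with $Z_\kappa\widetilde B=\widetilde B$. Along $\partial V_b$ we have $d\widetilde B=dB+(B-Z_\kappa B)\,ds$. Hence
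$$X_{\widetilde B}=\nabla A/\nu+(B-Z_\kappa B)X_s,\qquad \xi=X_{\widetilde B}-(X_{\widetilde B}s)Z_\kappa .$$
Put
$$D_A=ds(\nabla A)=\alpha\,ZA+\beta qA,\qquad D_B=ds(\nabla B)=\alpha\,ZB+\beta qB.$$
Then $X_sA=D_B/\nu$, $X_sB=-D_A/\nu$ and $X_{\widetilde B}s=D_A/\nu$. Therefore
$$\nu\,\xi A=q+BD_B-D_AZ_\kappa A-D_BZ_\kappa B,\qquad \nu\,\xi B=-BD_A.$$
By (4.1), the equation $Z_\kappa s=1$ reads
$$q=\alpha q|Z^\perp|^2+D_AZ_\kappa A+D_BZ_\kappa B.$$
Substituting gives the exact formula
$$\nu\,\xi A=\alpha\bigl(q|Z^\perp|^2+B\,ZB\bigr)+\beta qB^2.$$
Now (4.2) and (3.2) give (4.4).

If $\alpha=B=0$, these formulas give $\xi A=\xi B=0$, so $\xi\in\ker dW$. Also $X_{\widetilde B}$ lies in the span of $\nabla A$ and $\nabla B$. Taking components in $\ker dW$ gives $\xi=-(D_A/\nu)Z^\perp$, which is (4.5). ∎

## 5. Comparison with the fan

Let $K^R_c=\{A\ge c\}\cap\partial V\subset S^*\mathbb T$. The superscript records that $A$ and $V$ depend on $R$.

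**Proposition 5.1.** *For all large $R$ we have $K^R_0\supset\Lambda$, and this inclusion is trivial.*

*Proof.* Take $\kappa=0$ and $b=2$ in Lemma 4.1. Then $\xi A=\alpha(1-A^2+O(\eta))$ with $\alpha>0$. Fix $c_1<1$. For large $R$ it follows that $\xi A>0$ on $\{0\le A\le c_1\}$. So the sets $K_c^R$ with $0\le c\le c_1$ are forward invariant and have the same attractor. By Lemma 2.1(b),
$$K^R_c\supset K^R_{c'}\text{ is trivial for }0\le c\le c'\le c_1. \tag{5.1}$$

Choose $R_0$ so that, for $R\ge R_0$, statement (5.1) holds with $c_1=3/4$, and $|A-\operatorname{Re}w|<1/10$. The latter is possible by (3.3). For any $R,R'\ge R_0$ we then have
$$K^R_0\supset K^{R'}_{1/4}\supset K^R_{1/2}\supset K^{R'}_{3/4}.$$
Both composites of two consecutive inclusions are trivial by (5.1). By the two-out-of-six property of equivalences, all three inclusions are trivial.

For $j\ge1$ choose $R_j\ge R_0$ so that (5.1) holds with $c_1=1-4^{-j}$, and $|A-\operatorname{Re}w|\le4^{-j-1}$. Put $K_j=K^{R_j}_{1-4^{-j}}$. Then
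$$\{\operatorname{Re}w\ge1-\tfrac34\,4^{-j}\}\subset K_j\subset\{\operatorname{Re}w\ge1-\tfrac54\,4^{-j}\}.$$
So the $K_j$ decrease, and their intersection is $\Lambda$.

Each inclusion $K_0^R\supset K^{R_j}_{3/4}\supset K_j$ is trivial. Hence so is each $K_j\supset K_{j+1}$. Lemma 2.1(a) finishes the proof. ∎

## 6. Construction of the collection

Fix $R$ large enough for the preceding statements and for the strict inequalities below.

**Step 1: the Lefschetz fibration.** Let $E=\{\varphi\le1,\ |W|\le\frac12\}$. By (4.2), $Z^\perp\neq0$ on $E\cap\{\varphi\ge0.9\}$. So $\varphi$ has no critical points on the fibres of $W$ in that region. Thus $W|_E$ is a Stein Lefschetz fibration. Rounding its corners gives $V_{1/2}$, and
$$F=\{W=\tfrac12,\ \varphi\le0.9\}\subset\partial V_{1/2}$$
is a fibre with a collar removed.

**Step 2: symmetric thimbles.** Let $c\in V$ be a critical point and put $\vartheta=\arg W(c)$. Take the radial path from $W(c)$ out to the circle $|W|=\frac12$. It contains no other critical value.

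The thimble $\Delta_c$ over this path is swept out by the gradient lines of $\operatorname{Re}(e^{-i\vartheta}W)$ leaving $c$. Along such a line, wherever $1/4\le\varphi\le 1$,
$$\frac{d\varphi}{d|W|}=\frac{\operatorname{Re}(e^{-i\vartheta}ZW)}{q}\le1+O(\eta).$$
The line starts at $\varphi=O(\eta)$, so it stays in $\{\varphi\le\frac14+\frac12+O(\eta)\}$.

Thus the $\Delta_c$ are pairwise disjoint Lagrangian discs in $\{A<0,\ \varphi<0.9\}$. They satisfy $g\Delta_c=\Delta_{gc}$ for $g\in G$. They do not depend on $\kappa$, because the horizontal distribution does not. The paths are radial, so $\lambda_\kappa|_{\Delta_c}=\lambda|_{\Delta_c}$.

On each $\Delta_c$ take the primitive of $\lambda$ that vanishes at $c$. Extend these primitives and average over $G$. This gives an invariant function $f$, with compact support in $\{A<0,\ \varphi<0.9\}$, such that $\lambda_\kappa-df$ vanishes on every $\Delta_c$ for every $\kappa$.

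The Liouville field of $\lambda_\kappa-t\,df$ is $Z_\kappa-tX_f$. The support of $f$ meets $\partial V_{1/2}$ only where that boundary is $\{|W|=\frac12\}$. There $X_f|W|^2=O(1/\kappa)$, because $\nabla^\kappa|W|^2=\nabla|W|^2/\nu$. On the other hand $Z_\kappa|W|^2\ge\frac14+O(\eta)$ by (4.3).

Fix a large $\kappa_0$. Then $(V_{1/2},\lambda_{\kappa_0}-t\,df)$ is a Liouville domain for all $t\in[0,1]$, and Theorem 2.4 applies to $\lambda'=\lambda_{\kappa_0}-df$.

**Step 3: transport to the cotangent bundle.** Consider the path of Liouville domains with $G$-action
$$(V,\lambda)\leadsto(V,\lambda_{\kappa_0})\leadsto(V_{1/2},\lambda_{\kappa_0})\leadsto(V_{1/2},\lambda'),$$
obtained by varying first $\kappa$, then $b$, then $t$. On each boundary take the stop $\{A\ge0\}$ and the contact vector field $\xi$ with Hamiltonian $-B$.

In the first two stages, (4.4) shows that on $\{A=0\}$
$$\nu\,\xi A=\alpha(\varphi^2+O(\eta))+\beta q|W|^2>0.$$
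In the third stage nothing changes near $\{A\ge0\}$.

The completions of a path of Liouville domains are identified by a smooth family of exact symplectomorphisms that are cylindrical at infinity (Gray's theorem followed by Moser's argument; cf. [CE, §11.2]). With invariant cutoff functions the construction is equivariant. So we may regard all these stops, and the completed thimbles, as lying in $T^*\mathbb T$ with its standard $G$-action.

Let $K=\{A\ge0\}\cap\partial V_{1/2}$ be the final stop. Proposition 5.1 and Lemma 2.2 give
$$\Lambda\sim K_0^R\sim K .$$

**Step 4: $K\sim F$.** On $\partial V_{1/2}$ we have $|W|\le\frac12$. By (4.4), $\xi A\ge0$ on $K$. Equality holds only where $\alpha=B=0$, and there $W=\frac12$. The set $K$ is forward invariant under $\xi$. By (4.5), so is $F$.

The attractor $K_\infty$ is compact and invariant under the flow in both directions. At a point where $A|_{K_\infty}$ is minimal we have $\xi A=0$, so $A=\frac12$ there. Hence $W=\frac12$ on all of $K_\infty$. It follows that $\xi A=0$ on $K_\infty$, so (4.5) holds on $K_\infty$.

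At a point where $\varphi|_{K_\infty}$ is maximal we have $\xi\varphi=0$, so $Z^\perp=0$. By (4.2), $\varphi=\frac12+O(\eta)$ at that point. Thus $K_\infty\subset F\subset K$. So $K$ and $F$ have the same attractor, and Lemma 2.1(b) gives $K\sim F$.

**Step 5: conclusion.** By Theorem 2.4, the completed thimbles form a full exceptional collection in $\mathcal W(F)$. Each is contractible, so it determines an object up to isomorphism and shift.

If $g$ fixes $c$, then $g\Delta_c\cong\Delta_c[d]$ for some $d$. Since $g$ has finite order and $\Delta_c$ is exceptional, $d=0$. We may therefore grade one thimble in each orbit and transport the grading by $G$. The resulting collection is $G$-stable.

Since $F\sim\Lambda$, we obtain a $G$-stable full exceptional collection in $\mathcal W(\Lambda)$. Theorem 2.3 carries it to $\operatorname{Perf}(X)$. This proves (1)–(3) of Theorem A. ∎

## 7. Automorphisms and descent

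We also write $E_i$ for any base change of $E_i$. Since $X$ is smooth and projective over $\mathbb Z$, the relations in Theorem A(1) persist after base change to any scheme $U$, with $\mathcal O_U$ in place of $\mathbb Z$. If $U$ is affine, the $E_i$ generate $\operatorname{Perf}(X_U)$.

The next lemma contains the last assertion of Theorem A.

**Lemma 7.1.** *Let $U$ be a scheme and $a$ a $U$-automorphism of $X_U$. Zariski-locally on $U$ there is $g\in G$ with $a^*E_i\cong g^*E_i$ for all $i$.*

*Proof.* Let $\pi\colon X_U\to U$ be the projection. Suppose that a perfect complex $Q$ on $X_U$ is isomorphic to $E_j$ on the geometric fibre over a point $t$. Then $R\pi_*R\mathcal Hom(E_j,Q)$ is perfect, and its fibre at $t$ is one-dimensional and in degree $0$. So it is a line bundle near $t$. A local generator is a map $E_j\to Q$ that is an isomorphism on the fibre. By properness it is an isomorphism over a neighbourhood of $t$.

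This reduces the lemma to $U=\operatorname{Spec}k$ with $k$ algebraically closed. By Demazure [De], $\operatorname{Aut}(X_k)$ is a smooth algebraic group, generated by its identity component and $G$. The elements of the identity component that fix the class of $E_i$ form a subgroup. By the first paragraph, applied to the universal automorphism, this subgroup is open. So it is the whole identity component. ∎

**Lemma 7.2.** *The collection can be reordered so that each $G$-orbit is an interval consisting of mutually orthogonal objects.*

*Proof* (as in [BDM, §2]). Draw an arrow $i\to j$ if $i\ne j$ and $R\operatorname{Hom}(E_i,E_j)\ne0$. This graph is $G$-invariant and has no directed cycle. A nontrivial path from $i$ to $gi$ would close up to a cycle when concatenated with its translates under the powers of $g$. So the induced graph on orbits has no loops or cycles. Order the orbits compatibly with it. ∎

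**Proof of Theorem B.** Let $O$ be a $G$-orbit of indices. For an $S$-scheme $U$, let $\mathcal G_O(U)$ be the groupoid of perfect complexes on $\mathcal X_U$ that, étale-locally on $U$, correspond to some $E_i$ with $i\in O$ under a trivialization of $\mathcal X$. By Lemma 7.1, this condition does not depend on the trivialization.

Such complexes have no negative self-Ext, so they satisfy descent. Their automorphism sheaf is $\mathbb G_m$. Thus $\mathcal G_O$ is a $\mathbb G_m$-gerbe over its sheaf of isomorphism classes. That sheaf is étale-locally the constant sheaf $O$, because the $E_i$ are pairwise non-isomorphic on every fibre. It is therefore represented by a finite étale $S$-scheme $S_O$ of degree $|O|$.

The tautological complex $\mathcal E_O$ on $\mathcal X\times_S\mathcal G_O$ has weight $1$. Perfect complexes of weight $-1$ on $\mathcal G_O$ form a twisted category $\operatorname{Perf}(S_O,\tau_O)$. Tensoring with $\mathcal E_O$ and pushing forward along $\mathcal X\times_SS_O\to\mathcal X$ defines an $S$-linear functor
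$$\Phi_O\colon\operatorname{Perf}(S_O,\tau_O)\to\operatorname{Perf}(\mathcal X).$$
It has a right adjoint $\Psi_O$, given by relative $R\mathcal Hom$ from $\mathcal E_O$. Both functors commute with étale base change.

Over an affine $U$ that trivializes $\mathcal X$, the functor $\Phi_O$ is
$$(Q_i)_{i\in O}\longmapsto\bigoplus_{i\in O}Q_i\otimes E_i.$$
By Theorem A and Lemma 7.2, the following statements hold over such a $U$:

* the unit $\mathrm{id}\to\Psi_O\Phi_O$ is an isomorphism;
* $\Psi_{O'}\Phi_O=0$ when $O'$ comes after $O$;
* an object killed by every $\Psi_O$ is zero.

All three can be checked étale-locally, so they hold over $S$. Together they give the semiorthogonal decomposition. ∎

**Proof of Corollary C.** Over a finite separable extension of $k$, the torus splits and the open orbit has a point. So $\mathcal X$ is an étale form of some $X_k$.

Apply Theorem B with $S=\operatorname{Spec}k$. Each component of each $S_j$ is the spectrum of a finite separable extension $L/k$. It contributes $D^b(D)$ for a central division $L$-algebra $D$. This proves (1). Additivity of K-theory gives (3), with $\mathcal A$ the product of these division algebras.

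The classes $[E_i]$ form a basis of $K_0(X_{k^s})$. An element of the Galois group acts on $X_{k^s}\cong\mathcal X_{k^s}$ by its action on coefficients, composed with a $k^s$-automorphism. The first fixes each $E_i$, since $E_i$ is defined over $\mathbb Z$. The second permutes the $E_i$ by Lemma 7.1. This proves (2). ∎

## 8. Proof of Theorem D

Write $\bar k$ for $k$ in the first case and for $k^s$ in the Galois case. By Theorem A, the groups $K_0(X_{\bar k})$ and $K_0((X\times X)_{\bar k})$ do not depend on the field. By §7, every element of $\Gamma$ acts on $K_0(X_{\bar k})$ as some element of $G$ does. Taking determinants, the two elements also act in the same way on the Picard group.

Hanlon, Hicks and Lazarev [HHL, Thm. A and Cor. B] resolve the diagonal of $X$ by line bundles. The $j$-th term has one summand for each $j$-dimensional cell of the arrangement $\{x(v_\rho)\in\mathbb Z\}$ in $M_{\mathbb R}/M$. For $x$ in the cell, that summand is
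$$\mathcal O\Bigl(\sum\lfloor x(v_\rho)\rfloor D_\rho\Bigr)\boxtimes\mathcal O\Bigl(\sum\lfloor -x(v_\rho)\rfloor D_\rho\Bigr).$$
This description is $G$-invariant. Hence
$$[\mathcal O_\Delta]=\sum_{L,L'}\varepsilon(L,L')\,[L\boxtimes L']$$
for a finitely supported $\Gamma$-invariant function $\varepsilon\colon\operatorname{Pic}\times\operatorname{Pic}\to\mathbb Z$. So every $y\in K_0(X_{\bar k})$ has the expansion
$$y=\sum_Lc_L(y)[L],\qquad c_L(y)=\sum_{L'}\varepsilon(L,L')\,\chi(y\otimes L'). \tag{8.1}$$
If a subgroup $H\subset\Gamma$ fixes $y$, then $c_L(y)$ is constant on $H$-orbits of line bundles.

**(1) ⇒ (2).** Let $H$ be the stabilizer of $E_i$. The object $E_i$ has only scalar automorphisms and no negative self-Ext. So the obstruction to linearizing it is a class $\tau\in H^2(H,\bar k^\times)$, with continuous cohomology in the Galois case.

The Euler form is unimodular, so there is a unique class $y$ with $\chi(y,E_j)=\delta_{ij}$ for all $j$. It is fixed by $H$. Let $H_L\subset H$ be the stabilizer of $L$. Summing over representatives of the $H$-orbits, (8.1) gives
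$$1=\sum_Lc_L(y)\,[H:H_L]\,\chi(L,E_i). \tag{8.2}$$

By (1), $L$ is $H_L$-equivariant. So each $\operatorname{Ext}^j(L,E_i)$ is a $\tau$-twisted representation of $H_L$, semilinear in the Galois case. Taking determinants shows that its dimension kills $\tau|_{H_L}$. Thus $\chi(L,E_i)\,\tau|_{H_L}=0$, and corestriction gives $[H:H_L]\,\chi(L,E_i)\,\tau=0$. By (8.2), $\tau=0$.

**(2) ⇒ (3).** This is immediate.

**(3) ⇒ (1).** Let $L$ be a line bundle with stabilizer $H$. Its class is an integer combination of $H$-orbit sums of members of the collection. Each orbit sum is the class of an $H$-equivariant complex. Taking determinants linearizes $L$.

Finally, suppose that $\Gamma$ fixes a $\bar k$-point. Trivialize $L$ at that point, and normalize the isomorphisms $\gamma^*L\cong L$ to respect the trivialization. They then satisfy the cocycle condition, so (1) holds.

In the Galois case, the classes $\tau$ are, up to sign, the Brauer classes of the division algebras in Corollary C. When they vanish, $\mathcal A$ is étale. ∎
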